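# Non-round embedded self-shrinking spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brendle proved that an embedded self-shrinking two-sphere in $\mathbb R^3$ is round. We disprove the corresponding conjecture in higher dimensions. The construction also gives topologically trivial singular area-minimizing hypercones in every large dimension.

## 1. Introduction

A *self-shrinker* is a hypersurface of $\mathbb R^N$ that is critical for $\int e^{-|x|^2/2}$. Self-shrinkers model the singularities of mean curvature flow. A well-known conjecture asserts that an embedded self-shrinker diffeomorphic to a sphere is round; see [CLW, Remark 1.2].

The conjecture holds for $N=3$ (Brendle [B]), for mean convex hypersurfaces (Huisken [H]), and for hypersurfaces of revolution (Kleene–Møller [KM]). Its analogues fail for immersions [DK] and for $\lambda$-hypersurfaces [CLW]. Closed embedded shrinkers of other topological types are known, for example [Ri]. To my knowledge the conjecture was open for every $N\ge4$.

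**Theorem 1.** *There is an integer $N_0$ such that, for every positive multiple $N$ of $N_0$, $\mathbb R^N$ contains a smooth closed embedded self-shrinker that is smoothly isotopic to $S^{N-1}$ and is not round.*

The parallel question for minimal hyperspheres of $S^n$ is Chern's spherical Bernstein problem. It was settled by Hsiang, Tomter and, most recently, Qin–Wang–Zhou; see [QWZ]. Ilmanen and White [IW] asked whether cones over non-equatorial hyperspheres can minimize area. Cui [C] answered yes for a finite list of examples, all with $n$ even. We obtain all large dimensions.

**Theorem 2.** *For every sufficiently large $n$, $S^n$ contains a non-equatorial embedded minimal hypersphere, isotopic to an equator, whose cone is area-minimizing.*

The dimension thresholds are not explicit, and the shrinker conjecture remains open in low dimensions.

**Method.** Haslhofer and Ketover [HK] found non-planar minimal spheres by elongating an ellipsoid. The anisotropy raises the index of the obvious solutions, and a new sphere appears, resembling parallel sheets joined by a neck. We borrow the picture of sheets joined by necks and work in Gaussian space, which has no parameter to stretch.

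A similar anisotropy comes from large dimension. After a reduction by Clifford systems, the weight converges to $e^{-t^2/2-|u|^2}$ on $\mathbb R\times\mathbb R^2$. For this weight we find a minimal disk with three sheets and two necks, using shooting in place of min-max (§2). We show that it has no non-radial Jacobi fields (§3). We then close it up in finite dimension, using a mean convex foliation of the outer region for uniform estimates (§4).

The reduction is that of the composed foliations of [FKM, Ra]. Zhang [Z] used large-exponent Gaussian limits to transfer closed shrinkers to spheres, and announces an anisotropic version. Our model is noncompact, and its end determines the topology.

## 2. The model disk

Put $f=t^2/2+|u|^2$. For a surface of revolution $|u|=\rho(t)$ write
$$p=\rho',\quad \alpha=\arctan p,\quad s=\sin\alpha,\quad c=\cos\alpha,\quad q=\alpha',\quad h=\rho^{-1}-2\rho,\quad A=1+\rho^{-2}.$$
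The surface is critical for $\int e^{-f}$ exactly when
$$q=tp+h.\qquad\text{Then}\quad q'=t(1+p^2)q-Ap.\tag{1}$$
Set $w=\rho p$, $y=-1-w'$, $\omega=2\rho^2e^{1-2\rho^2}\le1$ and $\eta=\omega c^2$. Then
$$c^2y=-1-\rho q=2\rho^2-2-tw,\qquad \eta'=-2t\omega s^2=-2t(\omega-\eta).\tag{2}$$
Thus $\eta$ increases for $t<0$ and decreases for $t>0$. Moreover,
$$s^2\le1-\eta,\qquad 1-\eta(t)\le(1-\eta(0))e^{t^2}\quad(t\ge0).\tag{3}$$

For $T\ge\sqrt2$, let $\Gamma_T$ be the solution meeting the axis orthogonally at $t=-T$. Near that point it is an analytic graph $t=-T+T\rho^2/4+\cdots$, depending smoothly on $T$. We follow it as long as it is a graph over $t$; it continues while $\eta$ stays away from $0$. Since it is not the cylinder $\rho^2=1/2$, the zeros of $p$ are simple and $\eta<1$. Write $\xi=t+T$.

**Lemma 3.** *The function $\rho$ has a first critical point $t_1=-a<0$. On $[-T,t_1]$, $w$ is decreasing and convex, $y\le1$, and*
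$$p\le\frac{\rho}{2\xi},\qquad s^2\le\frac{w}{w+2\xi}.\tag{4}$$
*With $m=2\rho(t_1)^2-1>0$ and $\ell=T-a$,*
$$m\ge\frac{16}{T^2+6}-1,\qquad m(m+1)\le\frac8{T^2},\qquad \ell^2\le\frac{1+m}{2m}.\tag{5}$$
*In particular $m\le1.562$. Finally:*

- *$\ell\ge T/2$ if $m\ge1$ or $T\le1.68$;*
- *$\ell\ge0.47\,T$ if $T\le1.83$;*
- *$\ell\ge0.55\,T$ if $T=\sqrt2$.*

*Proof.* Expanding (2) gives $w=w_0-M\xi+w_2\xi^2+\cdots$, where
$$w_0=2/T,\qquad M=\tfrac12+3/T^2\le2,\qquad 6w_0w_2=\tfrac13M(M+1)+4(1-M)^2>0.$$
Put $K=(1+c^2y)/(\rho^2+w^2)$. Differentiating (2),
$$Z:=c^2w''=2wyK-t(1+y)-3w.$$
At a zero of $Z$ we have $K'=4wyK/(\rho^2+w^2)$, and hence
$$Z'=2(1+y)(1-yK)+8s^2y^2K.$$

As long as $w\ge0$ and $Z\ge0$, we have $y>-1$, and so $K>0$. Indeed, $y=-1$ would give $K\ge0$ and $Z=-w(2K+3)$, forcing $w=w'=0$.

Suppose $Z$ has a first zero while $w\ge0$. If $y\le0$ there, then $Z'>0$. If $y>0$, convexity gives $w\le w_0-(1+y)\xi$. Since $w_0\le T$, this implies $-t(1+y)\ge w+Ty$. Hence $0=Z\ge2w(yK-1)+Ty$, so $yK<1$ and again $Z'>0$. This is impossible at a first zero, so $Z>0$.

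If $w$ stayed positive, then $y\to-1$ and $Z<0$ for large $t$. Thus $t_1$ exists. There $w'=-m$ and $0<Z=-t_1m$, so $t_1<0$.

Now $\rho^2=2\int w\ge2w\xi$ gives (4). Convexity and $m\le-w'\le M$ give
$$w_0^2/M\le\rho(t_1)^2\le w_0^2/m,\qquad m\ell^2\le\rho(t_1)^2\le w_0\ell.$$
This proves (5), and $\ell\ge T/2$ when $m\ge1$.

Suppose $\ell\le\lambda T$, where $\nu=3\lambda-1>0$ and $k=T-1/(\lambda T)\ge0$. Then $w\le w_0(1-\frac{\xi}{\lambda T})$ and $\rho^2\le w_0\xi(2-\frac{\xi}{\lambda T})$. By (2) and (4),
$$c^2y\le\frac{2\xi(\nu T-\xi)}{\lambda T^2},\qquad c^{-2}\le\frac{1+k\xi}{T\xi}.$$
Inserting these in $w_0=\ell+\int_0^\ell y\,d\xi$ yields
$$2\le\lambda T^2+\frac{\nu^2}{\lambda}+\frac{\nu^3}{3\lambda}\Big(T^2-\frac1\lambda\Big).$$
The right side increases with $T$. It is less than $1.995$ at $(\lambda,T)=(0.55,\sqrt2)$, $(0.5,1.68)$ and $(0.47,1.83)$. The remaining claims follow. ∎

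Let $\mathcal N$ be the set of $T\ge\sqrt2$ for which $\rho$ has at least three critical points. Let $\mathcal G$ be the set for which it has exactly two and exists for all $t>-T$. Put $\mathcal A=\mathcal G\cup\mathcal N$. For $T\in\mathcal A$, let $t_2$ be the second critical point, $\rho_2=\rho(t_2)$ and $h_2=h(\rho_2)>0$.

**Lemma 4.** *Let $T\in\mathcal A$. On the increasing arc starting at $t_2$, wherever $t>0$,*
$$tq<c\,(0.8+s).\tag{6}$$
*In particular $t_2h_2<0.8$.*

*Proof.* Put $g=0.8+s$ and $k=s/g$. Where $tq=cg$,
$$(tq-cg)'=\frac gq\Big[0.8+s\big((1+k)q^2-\rho^{-2}\big)\Big].$$
Suppose the bracket is nonpositive. Then $s>0$ and $z=\rho q\in(0,1)$. Equation (1) reads $2=(1-z)\rho^{-2}+gs/z$, so
$$2\ge\frac{0.8}{s\,b}+\frac{gs}{z},\qquad b:=1+z-\frac{kz^2}{1-z}\in(0,2).$$
This is false for $s\le1/5$. Since $z^2/(1-z)\ge8z-4$, we have $b\le3/2$ when $k\ge1/8$, so it is also false for $1/5\le s\le4/15$.

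For $s\ge4/15$ we have $k\ge1/4$ and $b\le2-z$. Cauchy–Schwarz then gives $\sqrt{0.8/s}+\sqrt{gs}\le2$. For $s>0.45$ this contradicts the AM–GM inequality. For $s\le0.45$ the left side is at least $\sqrt{0.8/s}+1.03\sqrt s>2.02$. So the bracket is positive.

If (6) fails once, it therefore fails from then on. Then $p$ has no further zero, so $T\in\mathcal G$, and $(\log p)'\ge1.8/t$. Hence $\rho\le C+tp/2.8$ and $\alpha'\ge tp-2\rho\to\infty$, which is absurd. ∎

We record some consequences for $T\in\mathcal A$. First,
$$w'\ge-m\quad\text{on }[t_1,\min(0,t_2)].\tag{7}$$
To see this, put $x=2\rho^2\le1+m<3$. By (2), $y\le(x-2)/c^2$. If $x\le2$, this is at most $m-1$. If $x>2$, use $c^{-2}=\omega/\eta\le e^{1+m-x}$ and the monotonicity of $(x-2)e^{-x}$.

Now assume $t_2>0$. On $[t_1,0]$ we have $|s|\le|h(\rho(t_1))|(t-t_1)$, so (2) gives
$$(1+m)e^{-m}\le\eta(0)\le(1+m)e^{-m}+\frac{a^4m^2}{3(1+m)}.\tag{8}$$
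For $a\le1$ the right side decreases in $m\in[0.71,1.57]$, because $3(1+m)^2e^{-m}>4>m+2$ there.

On $[0,t_2]$ put $\sigma=|\alpha|$. There $q\le h_2$. Also $-\log\omega(\rho_2)=2\int_{\rho_2}^{1/\sqrt2}h\le h_2^2/4$, since $|dh/d\rho|\ge4$ on that range. Hence
$$\sigma\le h_2(t_2-t)\le0.8-h_2t,\qquad \sigma^2\le-\log\eta\le h_2^2/4.\tag{9}$$
Integrating $|p|=\tan\sigma$ gives
$$h_2(\rho(0)-\rho_2)\le-\log\cos0.8<0.362.\tag{10}$$
It follows that $\rho_2\ge0.224$. Otherwise $\rho(0)<0.315$ and $\eta(0)<0.45$, contrary to (8).

**Proposition 5.** *There is a compact interval $[T_-,T_+]\subset\mathcal G$, possibly a point, with $T_->\sqrt2$, every neighborhood of which meets both $\mathcal N$ and $[\sqrt2,\infty)\setminus\mathcal A$. For $T\in\mathcal G$ we have $q>0$ on $[t_2,\infty)$, and $p\to\infty$.*

*Proof.* The set $\mathcal N$ is open.

*$\mathcal A$ is closed.* Along a convergent sequence in $\mathcal A$, (9) and $t_2h_2<0.8$ bound $t_2$, and $\eta$ stays away from $0$ on $[t_1,t_2]$. So the limit has a second critical point. If it has no third, (6) passes to the limit and gives $tp\le2\rho+1.8/t$. The solution is then global.

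*$\sqrt2\notin\mathcal A$.* Otherwise $m\ge1$ and $a^2\le0.405$. By (7), $\rho^2\ge\frac12+m(\frac12-a^2)\ge0.595$ on $[t_1,\min(0,t_2)]$. Since $\rho_2^2<1/2$, we get $t_2>0$ and $\rho(0)>0.771$. By (8), $\omega(\rho_2)\le\eta(0)<0.7632$. Hence $\rho_2<0.466$ and $h_2>1.21$, contradicting (10).

*Large $T$ lie in $\mathcal N$.* The even solution $1-\frac54t^2+\frac5{96}t^4+\cdots$ of $v''-tv'+\frac52v=0$ has four zeros: it is negative at $t=1$, and all later coefficients are positive. Fix a compact interval containing these zeros in its interior. As $T\to\infty$ we have $m\to0$. By (3) and (4), on this interval $p\to0$ and eventually $A>5/2$. By (1),
$$(ec^2p')'+eAp=0,\qquad e=\exp\Big(-\int_0^t t(1+p^2)\Big).$$
Sturm comparison gives three zeros of $p$.

Take $T_-=\sup([\sqrt2,\infty)\setminus\mathcal A)$ and $T_+=\inf(\mathcal N\cap(T_-,\infty))$.

Finally let $T\in\mathcal G$. If $q\le0$ somewhere after $t_2$, then by (1) it stays negative and eventually decreases, which is impossible. So $p$ increases and $\rho\to\infty$. Then $tp>2\rho-1/\rho$ gives $\rho\gtrsim t^{3/2}$ and $p\to\infty$. ∎

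## 3. Jacobi fields

**Proposition 6.** *For $T\in\mathcal G$, every Jacobi field of $\Gamma_T$ in $L^2(e^{-f})$ is rotationally symmetric.*

Dots denote arclength derivatives along the profile. Put $\varpi=\rho e^{-f}$ and
$$\Delta G=\varpi^{-1}(\varpi\dot G)^{\cdot},\qquad DG=(\varpi c^2)^{-1}(\varpi c^2\dot G)^{\cdot}.$$
Equation (1) gives
$$\Delta G=c^2G''-tG',\quad\Delta\rho=h,\quad\Delta\alpha=-Asc,\quad D\rho=h-2s^2q,\quad Dp=-Ap.$$
On the $k$-th Fourier mode the Jacobi operator is
$$\Delta-k^2\rho^{-2}+\dot\alpha^2+c^2\rho^{-2}+s^2+2c^2.$$
For $k=1$ it maps $c$ to $2c$. So a Jacobi field of mode $k\ge1$ has radial part $c\psi$, where
$$D\psi+\big(2-(k^2-1)\rho^{-2}\big)\psi=0.$$
Here $\psi\in L^2(\varpi c^2)$, and $\psi$ is bounded near the axis. Suppose $\psi\not\equiv0$.

We use Barta's principle: if $g>0$ is a strict supersolution of this equation on an open interval, that interval contains no nodal interval of $\psi$. With $V$ the potential, it follows by applying
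$$\int(\dot\varphi^2-V\varphi^2)\varpi c^2\ge-\int\frac{Dg+Vg}{g}\varphi^2\varpi c^2$$
to cutoffs $\varphi$ of $\psi$.

### Modes $k\ge2$

We have $(D+2-3\rho^{-2})\rho=-2\rho^{-1}(1+\rho qs^2)$. It suffices to show that $1+\rho qs^2>0$.

This quantity equals $c^2(1-s^2y)$, so it is positive for $t\le\min(0,t_2)$ by Lemma 3 and (7). It is positive for $t\ge t_2$, since $q>0$ there. On $[0,t_2)$, (9) gives $t\le(0.8-\sigma)/(2\sigma)$ and $|p|\le1.3\sigma$. Thus
$$-\rho qs^2=(2\rho^2-1)s^2+\rho t|p|s^2\le1.562\sin^2(0.8)+0.75\,\sigma^2(0.8-\sigma)<1.$$
So these modes do not occur.

### Mode $k=1$: $\psi$ has at most one zero

We claim that $|t|q\le A/2$ wherever $q>0$ and $tp>0$.

- On the decreasing arc with $t<0$, equality would give $q'\le0$, while $A/(2|t|)$ has positive derivative. Since $q(t_1)<0$, equality is never reached.
- On the last arc with $t>0$, a violation would persist and make $q$ increasing, contradicting $\alpha<\pi/2$.

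Consequently $q^2\le hq+A|p|/2$ wherever $q>0$. Multiplying by $c^4$ gives $(c^2q)^2\le h\,c^2q+A/4$. Hence everywhere $2c^2q\le h+\sqrt{h^2+A}$.

For $g=(2+\rho)|p|$ we obtain, away from $t_1$ and $t_2$,
$$\frac{(D+2)g}{|p|}=(2+\rho)(1-\rho^{-2})+h+2c^2q\le\sqrt{h^2+A}-\frac{P}{\rho^2},$$
where $P=3\rho^3-2\rho^2-\rho+2$. The right side is negative, since $P(0)>0$ and
$$P^2-\rho^4(h^2+A)=1+(\rho-1)^4(\rho+1)(5\rho+3).$$
If $\psi$ had two zeros, one of its nodal intervals would lie in one of the three nodal intervals of $p$. Barta's principle excludes this.

### Mode $k=1$: $\psi$ has at least two zeros

Let $\dot\chi=c\psi$. Then $(\Delta\chi+3\chi)^{\cdot}=c(D+2)\psi=0$. After adding a constant, $(\Delta+3)\chi=0$. By Rolle's theorem it suffices to find three zeros of $\chi$.

Call an open interval $J\subset(-T,\infty)$ *good* if it carries a function $G>0$ such that:

- $(\Delta+3)G\ge0$, and this function is not identically zero;
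- $G$ is $C^1$ up to finite endpoints, and vanishes at those other than $-T$;
- $G$ has at most polynomial growth.

Every good interval contains a zero of $\chi$. Otherwise we may assume $\chi>0$ on $J$. The Wronskian $\varpi(\dot G\chi-G\dot\chi)$ is then nondecreasing and nonconstant, and it is nonnegative at the left endpoint. At a finite right endpoint it is nonpositive, a contradiction. If $J$ is unbounded, then eventually $(\chi/G)^{\cdot}\le-\varepsilon/(\varpi G^2)$, which makes $\chi$ negative.

We will find three disjoint good intervals. Two kinds are always available.

**(a)** The interval $(t_2,\infty)$ is good, because $(\Delta+3)(\rho\alpha)=\rho A(\alpha-sc)+2scq>0$.

**(b)** The interval $(-0.97,0.72)$ is good, as is any interval of length $1.75$ containing $0$. To see this, let $G$ be the first Dirichlet eigenfunction of $-\partial_t^2+t\partial_t$, with eigenvalue $\lambda$. For length $L$ and midpoint $t_0$, the test function $e^{t^2/4}\cos(\pi(t-t_0)/L)$ gives
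$$\lambda\le\pi^2/L^2+t_0^2/4+L^2/120-\tfrac12<3.$$
The function $G''$ solves the same equation with eigenvalue $\lambda-2$, and equals $tG'\le0$ at the endpoints. So $G''\le0$ by the maximum principle, and $\Delta G\ge-\lambda G$.

#### Case I: $T>1.83$ and $m<1$

Here $1-\eta\le1-2/e<0.265$ on $[t_1,0]$.

*The interval $(-T,-0.97)$ is good.* Put $x=-t-0.97$ and $G=x(x+1.45/0.97)$. Then
$$(\Delta+3)G\ge0.55+1.04x+x^2-2s^2.$$
This is positive for $t\ge t_1$, where $2s^2<0.53$. For $t\le t_1$, (4) gives $s^2\le1/(1+4\xi^2)$ and $s^2\le1/(1+T\xi)$, with $\xi\ge0.86-x$. Bounding these convex functions of $x$ by chords, and using $s^2\le1$ for $x\geq0.86$, we get
$$2s^2\le0.51+1.435x\quad(x\le0.4),\qquad 2s^2\le0.29+2x\quad(x\ge0.4).$$
Both resulting quadratics have negative discriminant.

The second interval is $(-0.97,0.72)$. If $t_2\ge0.72$, the third is given by (a).

If $t_2<0.72$, take $G=t^2-0.72^2$ on $(0.72,\infty)$. Then $(\Delta+3)G=B-1.5552$, where $B=2c^2+t^2$. By (3),
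$$B\ge2+t^2-0.53e^{t^2}>1.58\qquad(0.5\le t^2\le0.9).$$
At a first later point with $B=1.58$ we would have $s^2>0.66$. Then (6) gives
$$\tfrac t2B'>1.58-2c^2(1+0.8s+s^2)>0,$$
a contradiction. So $(0.72,\infty)$ is good.

#### Case II: $T\le1.83$ or $m\ge1$

Lemma 3 gives $T\le2$, $m\ge0.71$ and $0.3\le a\le1$. Let $-b<t_1$ be the point where $w=0.035$. Then $b\le a+0.05$. Put $L=T-b$.

*The interval $(-T,-b)$ is good.* Put $x=-t-b$, $G=x(x+1.93/b)$ and $\gamma=3.86/b-2b$. Then
$$(\Delta+3)G=0.07-2s^2+x(x+\gamma).$$
By convexity, $w\le0.035+\tilde w$ with $\tilde w=2x/(TL)$. Since $\tilde w+2\xi\ge1$, (4) gives
$$s^2\le0.035+\frac{x}{x+TL(L-x)}.$$
So we need $2/(x+TL(L-x))<x+\gamma$ on $[0,L]$. By convexity it suffices that
$$TL^2\gamma>2,\qquad L(L+\gamma)>2.$$

For fixed $T$, both quantities increase with $L$. By Lemma 3 we may therefore take $L=0.5T-0.05$ with $T\in[\sqrt2,2]$, or $L=0.47T-0.05$ with $T\in[1.68,1.83]$. The two quantities factor as
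$$(T/b)\,L^2\,(3.86-2b^2),\qquad (L/b)\,(3.86-2b^2+bL),$$
so they are log-concave in $T$ on each range. At the endpoints they exceed the following values.

| $T$ | $\sqrt2$ | $2$ | $1.68$ | $1.83$ |
|---|---|---|---|---|
| $TL^2\gamma$ | 2.18 | 2.84 | 2.04 | 2.09 |
| $L(L+\gamma)$ | 2.78 | 2.39 | 2.19 | 2.06 |

In view of (a), it remains to find a good interval inside $(-b,t_2)$. For $G_0=\rho^{1/3}\alpha$ we compute
$$(\Delta+3)G_0=\rho^{1/3}\Big[\tfrac73(\alpha-sc)+\frac{\alpha-sc-\frac23\alpha s^2}{3\rho^2}+\frac{2ts^2}{3\rho}\Big].$$
The function $\alpha-sc-\frac23\alpha s^2$ is odd and increasing in $\alpha$. Hence, with $\sigma=|\alpha|$,
$$(\Delta+3)G_0\le\tfrac23\rho^{-2/3}s^2\big(t-\tfrac73\rho\sigma\big)\quad\text{on }(t_1,t_2).\tag{11}$$
If $t_2\le0$, then $-G_0$ shows that $(t_1,t_2)$ is good. If $t_2+b\ge1.75$, use (b).

Otherwise put $G=0.018(t_2-t)-G_0$. It is positive on $[t_1,t_2)$ and vanishes at $t_2$. It is negative at $-b$, where $G_0>0.032>0.018\cdot1.75$. So it suffices to prove
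$$(\Delta+3)G_0\le0.018\,(3t_2-2t)\quad\text{on }(-b,t_2),$$
with strict inequality somewhere.

On $[-b,t_1]$ we have $\rho^2>0.85$ and $0\le\alpha<0.04$. The left side is then below $0.001$ and the right side is above $0.01$. On $[t_1,0]$ use (11).

For $[0,t_2]$, put $\mu=\rho_2h_2=1-2\rho_2^2\le0.9$ and $\kappa=1+\frac73\mu$. By (8), $(1-\mu)e^\mu\le\eta(0)<0.94$, so $\mu\ge0.31$. Lemma 4 and (9) give $t/t_2\le1-\sigma/0.8$ and $\rho/t_2\ge\mu/0.8$. Therefore (11) yields
$$\frac{(\Delta+3)G_0}{3t_2-2t}\le\frac23\rho_2^{-2/3}\,\frac{\sigma^2(0.8-\kappa\sigma)_+}{0.8+2\sigma}\le0.0281\Big(\frac2{1-\mu}\Big)^{1/3}\kappa^{-3/2}.$$
In the last step we used $0.8+2\sigma\ge2\sqrt{1.6\sigma}$ and maximized over $\sigma$. The final expression is log-convex in $\mu$, and is less than $0.018$ at $\mu=0.31$ and at $\mu=0.9$.

In both cases $\psi$ has at least two zeros, contradicting the previous subsection. This proves Proposition 6. ∎

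## 4. Closing up the disk

Let $\mathbf n=(n_1,n_2,n_3)$, $n=\sum n_i$ and $r=\sqrt{n-1}$. The group $\mathsf G=\prod O(n_i)$ acts on the sphere $M\subset\mathbb R^n$ of radius $r$. We write $\mathbf n\to\infty$ for $\min n_i\to\infty$. Let $F(0)=0$, with either
$$F'(t)=\frac{n-3/2}{r}(e^{t/r}-1)\qquad\text{or}\qquad F'(t)=r\tanh(t/r).\tag{12}$$
In both cases $F\to t^2/2$ locally smoothly, and $0\le F''\le1+2|t|/r$ for $|t|\le r$.

**Theorem 7.** *If $\min n_i$ is large enough, $M\times\mathbb R$ contains a smooth closed embedded $\mathsf G$-invariant hypersurface $\Sigma$ that is critical for $\int e^{-F(t)}$. It is equivariantly isotopic to $M\times\{0\}$, and $t$ is not constant on it.*

### The orbit space

The quotient $Q=M/\mathsf G$ is an octant of the two-sphere of radius $r$, with coordinates $a_i=|x_i|$. The orbit volume is proportional to $e^{-\Phi}$, where $\Phi=-\sum(n_i-1)\log a_i+\text{const}$. On the regular set, an invariant hypersurface is critical exactly when its quotient is critical for $\int e^{-\Phi-F}$ [HL]. We have
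$$\operatorname{Hess}\Phi=\frac{n-3}{n-1}\,g_Q+\sum(n_i-1)\frac{da_i^2}{a_i^2}.$$
The minimum $o$ of $\Phi$ is at $a_i^2=r^2(n_i-1)/(n-3)$. Normalize $\Phi(o)=0$, and use normal coordinates $u$ at $o$. As $\mathbf n\to\infty$, the metric becomes Euclidean and $\Phi\to|u|^2$, locally smoothly. We regard this limit as the case $\mathbf n=\infty$.

Put $\rho=|u|\le\pi r/2$. For large $n$, on the regular set,
$$\Delta_M\rho\le\rho^{-1}-0.9\rho.\tag{13}$$
So the outer level sets of $\rho$ form a mean convex foliation.

Fix $\delta=1/200$. By Proposition 5 and compactness, we can fix $R\ge10$ with the following property. For $T\in[T_-,T_+]$, the part $\rho\ge R-1$ of $\Gamma_T$ is a graph $t=\tau_T(\rho)$ with
$$0<\tau_T<\delta\rho/8,\qquad 0<\tau_T'<\delta/8.$$
For $T$ in a slightly larger compact interval $I$, the same holds up to $\rho=R+1$, and the profile has exactly two critical points before reaching that radius.

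### The exterior problem

On $\Omega=\{\rho\ge R\}\subset M$, the equation for a graph $t=\tau$ is
$$\operatorname{div}\frac{\nabla\tau}{W}+\frac{F'(\tau)}W=0,\qquad W=\sqrt{1+|\nabla\tau|^2}.\tag{14}$$
For $\mathbf n=\infty$, divergences and integrals refer to $e^{-|u|^2}du$. Call an invariant function *admissible* if $|\nabla\tau|\le\delta$ and $|\tau|\le\delta\rho$.

**Lemma 8.** *There is a neighborhood $U\subset C^{2,1/2}(S^1)$ of the constants in $[-\delta R/8,\delta R/8]$ with the following property. For $\mathbf n$ large or infinite, (14) has a unique admissible solution $S_{\mathbf n}\phi$ with boundary value $\phi\in U$. The map*
$$(\mathbf n,\phi)\mapsto S_{\mathbf n}\phi|_{\rho=R+1}\in C^{2,1/2}(S^1)$$
*and its derivative in $\phi$ are continuous, including at $\mathbf n=\infty$.*

*Proof. Coercivity.* By (13), $\operatorname{div}(\rho\nabla\rho)\le-\rho^2/2$ on $\Omega$. The weight vanishes on $\partial Q$. Integration by parts therefore gives
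$$\int\rho^2v^2\le16\int|\nabla v|^2$$
for invariant $v$ vanishing on $\partial\Omega$. At an admissible $\tau$ we have $F''\le2$ and $|F'|\le2\delta\rho$. Hence the quadratic form of minus the linearization of (14) is at least
$$(1-2\delta^2-32R^{-2}-8\delta^2)\int|\nabla v|^2\ge\tfrac12\int|\nabla v|^2.\tag{15}$$
The admissible class is convex, so admissible solutions are unique. Uniqueness also holds on the annulus $R\le\rho\le R+1$, and for the linearized problems in $H^1$.

*Boundary gradient.* In the coordinates $u$, the equations are uniformly elliptic in two variables, with locally convergent coefficients. By the $C^{1,\beta}$ and Schauder estimates, admissible solutions with bounded $C^{2,1/2}$ data subconverge as $\mathbf n\to\infty$. The convergence is in $C^2_{\rm loc}$ up to the boundary, and is smooth in the interior.

An admissible solution for $\mathbf n=\infty$ with constant data of size at most $\delta R/8$ is radial, by uniqueness. Integrating (14) gives
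$$\frac{|\tau'(R)|}{W}\le\frac{e^{R^2}}R\int_R^\infty\rho e^{-\rho^2}\Big(\frac{\delta R}8+\delta(\rho-R)\Big)d\rho\le\frac\delta{16}+\frac{\delta}{4R^2}.$$
By compactness, if $U$ is a small convex neighborhood of these constants and $\mathbf n$ is large, every admissible solution with data in $U$ satisfies $|\nabla\tau|\le\delta/4$ and $|\tau|\le\delta R/4$ on $\partial\Omega$.

*Global gradient.* Let $\mathbf n$ be finite, and let $\mathcal L$ be the Laplacian of the graph with drift $-\nabla F$. The Jacobi identity for $\partial_t$, with $\operatorname{Ric}_M=1-r^{-2}$, gives
$$\mathcal L\log W=|\mathrm{II}|^2+|\nabla\log W|^2+(1-r^{-2}-F'')(1-W^{-2})\ge-3\delta^3\rho/r.$$
Since $\operatorname{Hess}_Q\rho\ge0$, we also have $\mathcal L\rho\le\Delta_M\rho\le-\rho/2$. Thus $\log W-7\delta^3\rho/r$ has no interior maximum on the regular set.

It has none on a wall $a_i=0$ either. In the inward normal direction there, $W$ has zero derivative by symmetry, while $\rho$ has negative derivative. Hence $\log W\le\delta^2/32+11\delta^3$. It follows that $|\nabla\tau|\le\delta/2$ and $|\tau|\le\delta\rho/2$.

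*Conclusion.* These bounds improve strictly on admissibility. Together with (15), they give existence for finite $\mathbf n$ by the continuity method along $\lambda\phi$, $0\le\lambda\le1$. The solution is smooth in $\phi$. Compactness and uniqueness give $S_\infty$ and joint continuity.

By (15), linearized solutions with bounded data are uniformly bounded in weighted $H^1$. They therefore subconverge to the unique $H^1$ solution of the limiting linear problem. Restriction to $\rho=R+1$ is compact, by interior estimates, so the derivatives converge in operator norm. ∎

### The mismatch changes sign

For $T\in I$, put $\bar\tau=S_\infty(\tau_T(R))$ and $E(T)=(\tau_T-\bar\tau)(R+1)$.

Radial solutions satisfy $(\arctan\tau')'=|h|\tau'-\tau$, with $|h|\ge3$. For two solutions, let $d$ be their difference and $e$ the difference of their angles $\arctan\tau'$. If $e\ge0$ and $e>d$, then $d'\ge e$, and so $e'>2e$ and $(e-d)'>0$. These inequalities persist, and the two solutions cannot both remain graphs for all larger $\rho$.

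Comparing $0$ with $\bar\tau$ in this way shows that $\bar\tau'>0$. Now compare $\tau_T$ with $\bar\tau$.

- If $\tau_T'(R)>\bar\tau'(R)$, then $E>0$ and the angle of $\tau_T$ reaches $\pi/2$ while staying positive. So $T\in\mathcal N$.
- If the slopes agree, then $E=0$ and $T\in\mathcal G$.
- If $\tau_T'(R)<\bar\tau'(R)$, then $E<0$ and the angle reaches $0$ first. So $T\notin\mathcal A$.

By Proposition 5, $E$ takes both signs in every neighborhood of $[T_-,T_+]$.

### Proof of Theorem 7

Parametrize the initial disk $\{\rho\le R+1\}$ of $\Gamma_T$ by a rotation-equivariant map $X_T$, smooth in $T$. Choose an equivariant transverse field $V_T$ equal to $\partial_t$ for $\rho\ge R-1$. For small $v\in C^{2,1/2}$, consider the disk $X_T+vV_T$. Its collar is the graph of $\tau=\tau_T+v$. Define
$$\mathcal F_{\mathbf n}(T,v)=\Big(\text{weighted mean curvature},\ \big(\tau-S_{\mathbf n}(\tau|_{\rho=R})\big)\big|_{\rho=R+1}\Big).$$
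Then $\mathcal F_\infty(T,0)=(0,E(T))$.

Restrict to $v$ vanishing at the center, and take the second component modulo constants. The derivative in $v$ has Fredholm index zero: before these two modifications, it is a compact perturbation of the Dirichlet problem.

For $\mathbf n=\infty$, $T\in[T_-,T_+]$ and $v=0$, this derivative is injective. The radial part of a kernel element is a regular radial Jacobi field vanishing at the center, so it is zero. Each other Fourier mode agrees on the annulus with its exterior linearized solution, by (15). It thus extends to a Jacobi field in $L^2(e^{-f})$, and vanishes by Proposition 6.

Shrink $I$ so that the derivative is invertible throughout $I$. For large $\mathbf n$, the implicit function theorem gives $v_{\mathbf n}(T)$, continuous in $T$, with
$$\mathcal F_{\mathbf n}(T,v_{\mathbf n}(T))=(0,E_{\mathbf n}(T)),\qquad E_{\mathbf n}(T)\in\mathbb R.$$
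Moreover $v_{\mathbf n}\to0$ and $E_{\mathbf n}\to E$ uniformly. So $E_{\mathbf n}$ vanishes at some $T$.

For this $T$, the disk and the exterior graph coincide on the annulus, by uniqueness. Their union lifts to a closed embedded critical hypersurface $\Sigma$. It is smooth along the singular orbits, because (14) was solved on $M$ itself. Clearly $t$ is not constant on it.

Finally, let $v$ decrease to zero and slide the exterior graph vertically. This deforms the quotient into a surface of revolution equal to $\{t=0\}$ for $\rho\ge R+2$. Its profile is an embedded arc in a half-plane, and can be straightened by a compactly supported isotopy. These deformations lift to an equivariant isotopy from $\Sigma$ to $M\times\{0\}$. ∎

## 5. Proof of Theorem 1

Fix large $n_1,n_2$ and put $j=n_1+n_2$. Let $N$ be any sufficiently large multiple of $2^j$. Then $\mathbb R^N$ carries a Clifford system [FKM], that is, symmetric matrices $P_1,\dots,P_j$ with
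$$P_iP_k+P_kP_i=2\delta_{ik}\,\mathrm{Id}.$$
Put $n=N/2+1$ and $n_3=n-j$. Apply Theorem 7 with the first choice in (12).

Identify $M\times\mathbb R$ with $\mathbb R^n\setminus\{0\}$, using the radius $\varrho=(2n-3)e^{t/r}$. Then $e^{-F}$ is proportional to $\varrho^{n-3/2}e^{-\varrho/2}$. So $\Sigma$ is critical for Euclidean area with weight $\varrho^{-1/2}e^{-\varrho/2}$.

Write $\mathbb R^n=\mathbb R^j\times\mathbb R^{n_3}\ni(Y,z)$. By Whitney's theorem on even functions, a smooth $O(n_3)$-invariant function $\Psi$ on $\mathbb R^n\setminus\{0\}$ is a smooth function of $(Y,\varrho)$. Define $\tilde\Psi$ on $\mathbb R^N\setminus\{0\}$ by substituting
$$Y_i=\langle P_ix,x\rangle,\qquad\varrho=|x|^2.$$
The vectors $P_ix$ are orthogonal and have length $|x|$, so $|Y|\le\varrho$. On $\mathbb R^N$,
$$\nabla Y_i\cdot\nabla Y_k=4\varrho\,\delta_{ik},\quad\nabla\varrho\cdot\nabla Y_i=4Y_i,\quad|\nabla\varrho|^2=4\varrho,\quad\Delta Y_i=0,\quad\Delta\varrho=4(n-1).$$
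Each expression is $4\varrho$ times its counterpart on $\mathbb R^n$. By the chain rule,
$$\nabla\tilde\Psi_1\cdot\nabla\tilde\Psi_2=4\varrho\,\nabla\Psi_1\cdot\nabla\Psi_2,\qquad\Delta\tilde\Psi=4\varrho\,\Delta\Psi.\tag{16}$$

Let $\Psi$ be an invariant defining function of $\Sigma$. By (16), $\tilde\Sigma=\{\tilde\Psi=0\}$ is a compact regular level set. On $\Sigma$,
$$\Delta\Psi=\nabla\Psi\cdot\nabla\big(\log|\nabla\Psi|+\tfrac12\log\varrho+\tfrac12\varrho\big).$$
Hence on $\tilde\Sigma$,
$$\Delta\tilde\Psi=\nabla\tilde\Psi\cdot\nabla\big(\log|\nabla\tilde\Psi|+\tfrac12|x|^2\big).$$
This is the self-shrinker equation.

The equivariant isotopy of Theorem 7 pulls back in the same way to a smooth family of compact regular level sets, ending at a round sphere. So $\tilde\Sigma$ is smoothly isotopic to $S^{N-1}$.

It remains to show that $\tilde\Sigma$ is not round. For a unit vector $v\in\mathbb R^j$, choose unit vectors $x_\pm$ in the $\pm1$ eigenspaces of $P_v=\sum v_iP_i$, with $x_-\perp P_{v'}x_+$ for all $v'\perp v$. This is possible because $N/2\ge j$. At $\lambda x_++\mu x_-$ we have $Y=(\lambda^2-\mu^2)v$ and $\varrho=\lambda^2+\mu^2$. Thus every pair with $|Y|\le\varrho$ is attained.

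Since $\varrho$ is not constant on $\Sigma$, $|x|$ is not constant on $\tilde\Sigma$. A round self-shrinking sphere is centered at the origin, so $\tilde\Sigma$ is not round. ∎

## 6. Proof of Theorem 2

Write $n=n_1+n_2+n_3$ with all $n_i$ large, and use the second choice in (12). The weighted area is then the area for the metric $\operatorname{sech}^2(t/r)(g_M+dt^2)$, a round sphere with its poles removed. After rescaling, $\Sigma$ is a minimal hypersphere of the unit sphere $S^n$. It is not an equator, since the only invariant equator is $\{t=0\}$.

*Curvature.* We claim that $|\mathrm{II}|^2\le Cn$, with $C$ independent of $n$.

On $\{\rho\le R\}$, work first in the product metric. Two principal curvatures are bounded. The others are $O(1/a_i)$, with multiplicity $n_i-1=O(a_i^2)$. The conformal change alters each by $O(r^{-2})$, so the claim holds there after rescaling.

On $\{\rho\ge R\}$, the polar component $v$ of the unit normal lies in $[\frac12,1]$ and satisfies $\Delta v=-|\mathrm{II}|^2v$. Simons' inequality $\Delta|\mathrm{II}|\ge(n-1-|\mathrm{II}|^2)|\mathrm{II}|$ shows that $|\mathrm{II}|/v$ has no positive interior maximum. This proves the claim.

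*A tubular neighborhood.* The focal radius is therefore at least a constant times $n^{-1/2}$. The normal injectivity radius equals the focal radius. Otherwise Klingenberg's argument gives a geodesic, orthogonal to $\Sigma$ at both ends, that is locally shortest among curves with ends on $\Sigma$. Frankel's second variation argument excludes this, since $\Sigma$ is minimal and the Ricci curvature is positive.

*A subcalibration.* For large $n$, the signed spherical distance $\theta$ from $\Sigma$ is thus smooth on $\{|\theta|\le\pi/n\}$. Minimality and the curvature bound give $|\Delta_{S^n}\theta|\le C'n|\theta|$ there. Let $e_\varrho$ and $e_\theta$ be the unit radial and $\theta$ directions in $\mathbb R^{n+1}$. Define
$$X=\cos(n\theta/2)\,e_\theta+\sin(n\theta/2)\,e_\varrho\quad\text{for }|\theta|\le\pi/n,$$
and $X=\operatorname{sgn}(\theta)\,e_\varrho$ elsewhere. This unit field is locally Lipschitz away from the origin, and is normal to the cone. For $|\theta|\le\pi/n$,
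$$|x|\operatorname{div}X=\tfrac n2\sin(n\theta/2)+\cos(n\theta/2)\,\Delta_{S^n}\theta.$$
The first term has size at least $n^2|\theta|/(2\pi)$. So for large $n$, $\operatorname{div}X$ has the sign of $\theta$ everywhere. The divergence theorem, applied on each side of the cone as in [DP], shows that the cone minimizes area. ∎
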